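# Products of two Lindelöf spaces and the strength of square compactness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a regular Lindelöf space whose square has a closed discrete subspace of size $2^{\mathfrak c}$. This settles whether the Lindelöf degree of a product of two Lindelöf spaces can consistently be bounded by the continuum. We also show that square compactness is much stronger than weak compactness, answering a question that goes back to Hajnal and Juhász. The least weakly compact cardinal is never square compact. Under GCH every uncountable square compact cardinal is measurable. In ZFC, such a cardinal yields an inner model with a proper class of Woodin cardinals.

## 1. Introduction

A space is *$\kappa$-compact* if every open cover has a subcover of size $<\kappa$. The *Lindelöf degree* $L(X)$ is the least infinite $\mu$ such that $X$ is $\mu^+$-compact. A cardinal $\kappa$ is *$\lambda$-square compact* if $X^2$ is $\kappa$-compact whenever $X$ is $\kappa$-compact and has weight $\le\lambda$. It is *square compact* if this holds for all $\lambda$. Throughout, $\kappa$ is uncountable and $\mathfrak c=2^{\aleph_0}$.

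### Previous results

**Products of Lindelöf spaces.** The square of the Sorgenfrey line has Lindelöf degree $\mathfrak c$, and no larger value was known in ZFC. The problem whether $L(X\times Y)\le\mathfrak c$ for all Lindelöf $X,Y$ dates from the 1970s; see [Ta, Problem 7.1] and [U2, Question 1.1].

Consistent counterexamples were obtained by Shelah [Sh] and Gorelic [Go]. Usuba constructed counterexamples from CH together with a Kurepa tree or $\square(\omega_2)$ [U2]. He also showed that, after adding a Cohen real, the supremum of $L(X^2)$ over Lindelöf $X$ is the least $\omega_1$-strongly compact cardinal [U1]. The existence of a ZFC counterexample is stated as open in [U2].

**Square compactness.** Hajnal and Juhász [HJ] proved that square compact cardinals are weakly compact. Strongly compact cardinals are square compact. Buhagiar and Džamonja [BD] proved that, when $\kappa^{<\kappa}=\kappa$, the cardinal $\kappa$ is $\kappa$-square compact if and only if it is weakly compact. Marun [Ma] removed the arithmetic hypothesis.

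Whether square compactness is equivalent to weak compactness, and what its consistency strength is, are recorded in [BD] as open since [HJ]. Usuba's theorem separates the two notions in Cohen extensions, but weak compactness remained the best lower bound on consistency strength.

### New results

All spaces constructed below are zero-dimensional and Hausdorff.

**Theorem A (ZFC).** *There is a Lindelöf space $X$ such that $X^2$ has a clopen discrete subspace of size $2^{\mathfrak c}$.*

**Theorem B (ZFC).** *Let $\lambda$ be an infinite cardinal such that no cardinal $\le\lambda$ is subtle. There is a space $X$ of weight $\le 2^\lambda$ such that $L(X)\le\mathfrak c$ and $X^2$ has a clopen discrete subspace of size $\lambda$.*

Every subtle cardinal has weakly compact cardinals below it. So Theorem B applies to all $\lambda$ up to and beyond the least weakly compact cardinal.

Following Schanker [Sc], call $\kappa$ *weakly measurable* if, for every family of at most $\kappa^+$ subsets of $\kappa$, some $\kappa$-complete filter containing the co-bounded sets contains each member of the family or its complement.

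**Theorem C.** *If $\kappa$ is $2^\kappa$-square compact, then $\kappa$ is weakly measurable. If also $2^\kappa=\kappa^+$, then $\kappa$ is measurable.*

**Theorem D.** *If $\theta>\mathfrak c$ is regular and $\square(\theta)$ holds, there is a Lindelöf space $X$ of weight $\le\theta$ such that $X^2$ is not $\theta$-compact.*

**Corollary E.**

1. *The least weakly compact cardinal $\kappa$ is not $2^\kappa$-square compact.*
2. *If $\kappa$ is $\lambda$-square compact, then $\square(\theta)$ fails for all regular $\theta$ with $\kappa\le\theta\le\lambda$.*
3. *If $\kappa$ is $\kappa^+$-square compact, there is an inner model with a proper class of strong cardinals and a proper class of Woodin cardinals.*

*Proof.* Part (1) follows from Theorem B. A $\kappa$-square compact $\kappa$ is weakly compact [Ma], and hence inaccessible, so (2) follows from Theorem D.

For (3), part (2) shows that $\square(\kappa)$ and $\square(\kappa^+)$ fail, and therefore $\square_\kappa$ fails. By [JSSS], the failure of both $\square(\kappa)$ and $\square_\kappa$ at a countably closed regular $\kappa\ge\aleph_3$ gives the stated inner model. ∎

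Part (1) gives a cardinal that is $\kappa$-square compact but not $2^\kappa$-square compact. This is a separation of the kind requested in [Ma, Question 1]. We do not decide whether square compactness implies strong compactness.

Part (1) contradicts [BD, Theorem 6.1(2)], which asserts that the least weakly compact $\kappa$ can be $2^\kappa$-square compact. The approach there derives $\lambda$-square compactness from a $\lambda$-filter extension property. For $\lambda=2^\kappa$, that property applied to $\mathcal P(\kappa)$ makes $\kappa$ measurable. At a non-measurable $\kappa$, the approach can therefore cover only $\lambda<2^\kappa$.

**Sources of ideas.** Bernstein sets and the left/right asymmetry of the Sorgenfrey line are classical tools for product problems. Labelling the levels along a branch by reals appears in [U2]. Our use of first differences is in the spirit of the Erdős–Hajnal stepping-up method. The step-counting functions of Sections 4 and 5 resemble Todorčević's $\rho_2$.

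## 2. Preliminaries

Filters are proper. For regular $\kappa$, a space $X$ is $\kappa$-compact if and only if every $\kappa$-complete filter on $X$ has a cluster point in $X$.

Let $X$ be a subspace of a compact Hausdorff space $K$, and let $F$ be a filter on $X$. A set $S\subseteq K$ is *positive* if it meets every member of $F$, and *null* otherwise. Put
$$\operatorname{adh}F=\bigcap_{E\in F}\operatorname{cl}_K E .$$
This set is nonempty and compact, and the cluster points of $F$ in $X$ are the points of $X\cap\operatorname{adh}F$. A closed positive set meets $\operatorname{adh}F$. A clopen set is positive if and only if it meets $\operatorname{adh}F$.

**Lemma 2.1.** *Suppose $F$ is $\kappa$-complete and $f:K\to M$ is continuous, where $M$ is compact Hausdorff of weight $<\kappa$. Then*
$$\{x\in X:f(x)\in f[\operatorname{adh}F]\}\in F .$$

*Proof.* The open set $M\setminus f[\operatorname{adh}F]$ is a union of fewer than $\kappa$ closed sets. The preimage of each is closed and misses $\operatorname{adh}F$, so it is null. ∎

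For an infinite set $D$, let $\beta D$ be the space of ultrafilters on $D$. We identify $D$ with the principal ultrafilters and put $D^*=\beta D\setminus D$. For $E\subseteq D$, let $\widehat E=\{p\in\beta D:E\in p\}$. If $f$ is a function between discrete sets, $f(p)$ denotes the image ultrafilter; it depends continuously on $p$.

**Lemma 2.2.** *Suppose $X_0,X_1\subseteq\beta D$ are $\kappa$-compact and $X_0\cap X_1=D$. Then $X=X_0\oplus X_1$ is $\kappa$-compact and has weight $\le2^{|D|}$, and $X^2$ has a clopen discrete subspace of size $|D|$.*

*Proof.* The first two assertions are clear. The set $X_0\times X_1$ is clopen in $X^2$. Its intersection with the closed diagonal of $(\beta D)^2$ is $\{(d,d):d\in D\}$, which consists of isolated points. ∎

Let $\mathbb C$ be the Cantor set. We fix two colourings:

- $b:\mathbb C\to2$, taking both values on every uncountable closed set;
- $\chi:\omega^*\to2$, taking both values on $\widehat E\cap\omega^*$ for every infinite $E\subseteq\omega$.

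Both exist by Bernstein's recursion, since in each case there are $\mathfrak c$ sets to split and each has size at least $\mathfrak c$. Thus a closed subset of $\beta\omega$ containing infinitely many integers contains points of $\omega^*$ of both colours.

For a binary sequence $s$, let $|s|$ be its length. For incomparable binary sequences $s,t$, let $\Delta(s,t)$ be the first coordinate at which they differ.

## 3. Proof of Theorem A

Let $D={}^{\mathfrak c}2$, regarded as a discrete set. Fix distinct points $r_\alpha\in\mathbb C$ for $\alpha<\mathfrak c$.

For $t\in D$, the singleton $\{t\}$ and the sets
$$S_t(\alpha)=\{d\in D\setminus\{t\}:\Delta(d,t)=\alpha\}\qquad(\alpha<\mathfrak c)$$
partition $D$. Let $Z_t\subseteq D^*$ be the closed set of ultrafilters containing no piece of this partition. Let $f_t:\beta D\to\mathbb C\times2$ be the continuous extension of
$$d\longmapsto\bigl(r_{\Delta(d,t)},\,d(\Delta(d,t))\bigr),$$
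with an arbitrary value at $t$. On $\widehat{S_t(\alpha)}$ it has the constant value $(r_\alpha,1-t(\alpha))$.

**Lemma 3.1.** *We have $D^*=\bigcup_{t\in D}Z_t$, and $f_t=f_u$ on $Z_t\cap Z_u$.*

*Proof.* Given $p\in D^*$, define $t$ by requiring $\{d:d(\alpha)=t(\alpha)\}\in p$ for every $\alpha$. Then $p\in Z_t$.

Now let $p\in Z_t\cap Z_u$ with $t\ne u$, and put $\alpha=\Delta(t,u)$. Every $d$ agreeing with $t$ below $\alpha$ belongs to $S_t(\alpha)\cup S_u(\alpha)$, and this set is not in $p$. Hence $\Delta(d,t)=\Delta(d,u)<\alpha$ for $p$-almost all $d$. ∎

For $k<2$ put
$$B_k=\{(r,i)\in\mathbb C\times2:b(r)+i\equiv k\pmod 2\},$$
$$X_k=D\cup\bigcup_{t\in D}\bigl(Z_t\cap f_t^{-1}[B_k]\bigr).$$
The set $B_k$ meets every uncountable closed subset of $\mathbb C\times2$. It also meets every pair $\{(r,0),(r,1)\}$.

By Lemma 3.1, a point $p\in Z_t$ belongs to $X_k$ exactly when $f_t(p)\in B_k$. In particular $X_0\cap X_1=D$. By Lemma 2.2, it remains to prove that each $X_k$ is Lindelöf.

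Let $F$ be a countably complete filter on $X_k$, and put $H=\operatorname{adh}F\subseteq\beta D$. Suppose towards a contradiction that $H\cap X_k=\emptyset$. Then every singleton of $D$ is null.

**Step 1.** *For each $t\in D$, countably many of the sets $\widehat{S_t(\alpha)}$ cover a member of $F$.*

Suppose this fails for $t$. Then $F$ extends to a countably complete filter $F'$ on $X_k$ for which every $\widehat{S_t(\alpha)}$ is null. Put $H'=\operatorname{adh}F'$, so that $H'\subseteq H\cap Z_t$. The closed set $f_t[H']$ misses $B_k$, and is therefore countable.

By Lemma 2.1, $f_t(x)\in f_t[H']$ for $F'$-almost all $x$. Since the $r_\alpha$ are distinct, only countably many of the sets $\widehat{S_t(\alpha)}$ contain such an $x$. These sets and $\{t\}$ are $F'$-null. So some $x\in X_k\cap Z_t$ satisfies $f_t(x)\in f_t[H']$. But $f_t(x)\in B_k$, a contradiction.

For $s\in{}^{<\mathfrak c}2$, let $[s]=\{d\in D:s\subseteq d\}$. Call $s$ *positive* if $\widehat{[s]}$ is $F$-positive. Call $s$ *splitting* if $s^\frown0$ and $s^\frown1$ are both positive.

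**Step 2.** *Every positive node has a splitting extension.*

Suppose $s$ is a counterexample. The longest common initial segment of two incomparable positive nodes is splitting, so the positive extensions of $s$ form a chain. Choose $t\in D$ extending all of them.

By Step 1, $\widehat{[s]}\cap\widehat{S_t(\alpha)}$ is positive for some $\alpha$. Since $s\subseteq t$, we have $\alpha\ge|s|$. Then $(t{\restriction}\alpha)^\frown(1-t(\alpha))$ is a positive extension of $s$ that $t$ does not extend, a contradiction.

**Step 3.** *There are splitting nodes $s_n$ such that $s_n{}^\frown(n\bmod2)\subseteq s_{n+1}$ and the sequence $\langle r_{|s_n|}:n<\omega\rangle$ converges.*

Say that $V\subseteq\mathbb C$ is *dense above* a positive node $u$ if every positive extension of $u$ has a splitting extension $s$ with $r_{|s|}\in V$. This property passes to positive extensions of $u$.

Suppose $V'\cup V''$ is dense above $u$. Then one of $V',V''$ is dense above some positive extension of $u$. Indeed, if $u'\supseteq u$ witnesses that $V'$ is not dense above $u$, then $V''$ is dense above $u'$.

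Start with $u_0=\emptyset$ and $V_0=\mathbb C$, which is dense above $u_0$ by Step 2. Suppose the basic clopen set $V_n$ is dense above $u_n$. Choose a splitting $s_n\supseteq u_n$ with $r_{|s_n|}\in V_n$. Then choose a positive $u_{n+1}\supseteq s_n{}^\frown(n\bmod2)$ and one of the two halves $V_{n+1}$ of $V_n$ so that $V_{n+1}$ is dense above $u_{n+1}$. The sets $V_n$ shrink to a point $r$, and $r_{|s_n|}\to r$.

**Step 4.** *The contradiction.*

Choose $t\in D$ extending every $s_n$, and put $\alpha_n=|s_n|$. As $s_n$ is splitting, $\widehat{S_t(\alpha_n)}$ is positive. Pick $p_n\in H\cap\widehat{S_t(\alpha_n)}$. Then
$$f_t(p_n)=\bigl(r_{\alpha_n},\,1-(n\bmod2)\bigr).$$
Let $q_0$ be a cluster point of $\langle p_n:n\text{ odd}\rangle$, and let $q_1$ be a cluster point of $\langle p_n:n\text{ even}\rangle$. The $p_n$ contain distinct pieces of the partition associated with $t$, so $q_0,q_1\in H\cap Z_t$. By continuity, $f_t(q_i)=(r,i)$. One of these two values lies in $B_k$, so $H$ meets $X_k$. This contradiction proves Theorem A. ∎

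## 4. Proof of Theorem B

The idea is to assign to every nonprincipal ultrafilter on $\lambda$ a canonical nonprincipal ultrafilter on $\omega$.

### 4.1. An antichain

A regular uncountable $\lambda$ is *subtle* if, for every club $C\subseteq\lambda$ and every sequence $a_\gamma\in{}^\gamma2$ ($\gamma\in C$), there are $\gamma<\gamma'$ in $C$ with $a_\gamma\subseteq a_{\gamma'}$. The next lemma is essentially Friedman's characterization of the least subtle cardinal [Fr]. We include a proof.

**Lemma 4.1.** *If no cardinal $\le\lambda$ is subtle, there are pairwise incomparable binary sequences $g_\gamma$, for $2\le\gamma<\lambda$, with $|g_\gamma|\le\gamma$.*

*Proof.* For an infinite cardinal $\mu$ and $a,e\in{}^\mu2$, define $a*e\in{}^\mu2$ by $(a*e)(2\xi)=a(\xi)$ and $(a*e)(2\xi+1)=e(\xi)$. Two such interleavings are incomparable if their first components are, or if their second components are. Prefixing a bit does not change an infinite length, so two antichains of infinite sequences can be merged by using different prefixes.

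We first show by induction on $\lambda$ that there is an antichain $h^\lambda_\mu\in{}^\mu2$ indexed by the infinite cardinals $\mu<\lambda$. The case $\lambda=\omega$ is empty, and the successor case follows by merging.

Let $\lambda$ be an uncountable limit cardinal. There are a club $C\subseteq\lambda$ of infinite cardinals and an antichain $a_\nu\in{}^\nu2$ ($\nu\in C$). For regular $\lambda$, this follows from non-subtlety. For singular $\lambda$, take $C$ of order type $\operatorname{cf}\lambda$ with $\min C>\operatorname{cf}\lambda$, and let $a_\nu$ be the characteristic function of $\{\operatorname{otp}(C\cap\nu)\}$.

If $\nu<\nu'$ are consecutive in $C$ and $\nu\le\mu<\nu'$, pad $a_\nu$ with zeros to length $\mu$ and interleave it with $h^{\nu'}_\mu$. These sequences form an antichain. Merging it with the antichain for $\min C$ completes the induction.

For each infinite cardinal $\mu<\lambda$, choose distinct $e_\gamma\in{}^\mu2$ for $\mu\le\gamma<\mu^+$, and put $g_\gamma=\langle1\rangle^\frown(h^\lambda_\mu*e_\gamma)$. For $2\le n<\omega$, let $g_n$ consist of $n-1$ zeros followed by a one. ∎

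### 4.2. Counting steps

Call $\psi:\lambda\to\lambda$ *regressive* if $\psi(0)=0$ and $\psi(\gamma)<\gamma$ for $\gamma>0$. Given regressive maps $\psi_0,\psi_1,\dots$, define
$$\varphi_0=\mathrm{id},\qquad\varphi_{n+1}=\psi_n\circ\varphi_n,\qquad N(\gamma)=\min\{n:\varphi_n(\gamma)=0\}.\tag{1}$$
The function $N:\lambda\to\omega$ is defined everywhere because the ordinals are well-founded. For $p\in\beta\lambda$,
$$N(p)\in\omega^*\iff\varphi_n(p)\text{ is nonprincipal for every }n.\tag{2}$$
Indeed, $N$ takes only finitely many values on a set where some $\varphi_n$ is constant. Conversely, if $\varphi_n(p)$ is nonprincipal, then $N>n$ on a set in $p$.

**Lemma 4.2.** *If no cardinal $\le\lambda$ is subtle, there is a family $\mathcal N$ of functions $\lambda\to\omega$ such that, for every $p\in\lambda^*$:*

1. *$N(p)\in\omega^*$ for some $N\in\mathcal N$;*
2. *if $N,N'\in\mathcal N$ and $N(p),N'(p)\in\omega^*$, then $N(p)=N'(p)$.*

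*Proof.* Take the $g_\gamma$ from Lemma 4.1. For $t\in{}^\lambda2$, call $\gamma$ *exceptional for $t$* if $\gamma<2$ or $g_\gamma\subseteq t$. At most three ordinals are exceptional for $t$. Put $\psi_t(\gamma)=0$ for these, and $\psi_t(\gamma)=\Delta(g_\gamma,t)$ otherwise. This map is regressive.

For a sequence $\vec t=\langle t_n:n<\omega\rangle$, let $\varphi^{\vec t}_n$ and $N_{\vec t}$ be given by (1) from the maps $\psi_{t_n}$. Let $\mathcal N$ consist of all the $N_{\vec t}$.

*Part 1.* Given $q\in\lambda^*$, put $t(\xi)=i$ if $\{\gamma:\xi<|g_\gamma|,\ g_\gamma(\xi)=i\}\in q$. Put $t(\xi)=0$ if there is no such $i$. No fibre of $\psi_t$ belongs to $q$, so $\psi_t(q)$ is nonprincipal. Starting from $p$ and repeating this choice gives $\vec t$ with every $\varphi_n^{\vec t}(p)$ nonprincipal. Now apply (2).

*Part 2.* Suppose $\vec t\ne\vec u$ and both $N_{\vec t}(p)$ and $N_{\vec u}(p)$ are nonprincipal. Let $\xi_n=\Delta(t_n,u_n)$, with $\xi_n=\lambda$ if $t_n=u_n$. We prove by induction on $n$ that
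$$\varphi^{\vec t}_{n+1}(\gamma)=\varphi^{\vec u}_{n+1}(\gamma)<\xi_n\quad\text{for $p$-almost all }\gamma.\tag{3}$$

Inductively, $\varphi_n^{\vec t}$ and $\varphi_n^{\vec u}$ agree $p$-almost everywhere. Let $q$ be the common image of $p$, which is nonprincipal. We may assume $t_n\ne u_n$.

Suppose $\gamma$ is exceptional for neither $t_n$ nor $u_n$, and $g_\gamma$ does not differ from $t_n$ below $\xi_n$. Then $|g_\gamma|>\xi_n$, and $g_\gamma$ differs from one of $t_n,u_n$ at $\xi_n$. So
$$\gamma\in\psi_{t_n}^{-1}\{\xi_n\}\cup\psi_{u_n}^{-1}\{\xi_n\}.$$
By (2), this union is not in $q$. Hence $\psi_{t_n}(\gamma)=\psi_{u_n}(\gamma)<\xi_n$ for $q$-almost all $\gamma$, which proves (3).

Choose $m$ with $\xi_m$ least. Since $|g_\gamma|\le\gamma$, the maps $\psi_{t_n}$ and $\psi_{u_n}$ agree on all ordinals below $\xi_m$, for every $n$. By (3), for $p$-almost all $\gamma$ the two descents from $\gamma$ agree for the first $m+1$ steps and are then below $\xi_m$. They therefore agree at every step. Thus $N_{\vec t}=N_{\vec u}$ on a set in $p$. ∎

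### 4.3. The spaces

For $k<2$, let
$$X_k=\lambda\cup\{p\in\lambda^*:\text{for some }N\in\mathcal N,\ N(p)\in\omega^*\text{ and }\chi(N(p))=k\}.$$
Lemma 4.2 gives $X_0\cap X_1=\lambda$. By Lemma 2.2, it suffices to show that $X_k$ is $\mathfrak c^+$-compact.

Let $F$ be a $\mathfrak c^+$-complete filter on $X_k$, and suppose $H=\operatorname{adh}F$ misses $X_k$. Pick $p\in H$. It is nonprincipal, so $N(p)\in\omega^*$ for some $N\in\mathcal N$.

The closed set $N[H]\subseteq\beta\omega$ contains no point of $\omega^*$ of colour $k$. Hence $A=N[H]\cap\omega$ is finite. The clopen set $\{x\in\beta\lambda:N(x)\notin A\}$ contains $p$, so it is positive.

Since $\beta\omega$ has weight $\mathfrak c$, Lemma 2.1 gives $x\in X_k$ with $N(x)\in N[H]\setminus A$. Then $N(x)\in\omega^*$, and $\chi(N(x))=k$ by Lemma 4.2(2). This contradiction proves Theorem B. ∎

## 5. Proof of Theorem C

A $2^\kappa$-square compact cardinal is weakly compact [HJ]. So assume that $\kappa$ is weakly compact and that $\langle A_\alpha:\alpha<\kappa^+\rangle$ witnesses that $\kappa$ is not weakly measurable. By Lemma 2.2, it suffices to construct $\kappa$-compact $X_0,X_1\subseteq\beta\kappa$ with $X_0\cap X_1=\kappa$.

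### 5.1. A tree of sets

Write $\subseteq^*$ for inclusion modulo bounded subsets of $\kappa$. For every limit $\delta<\kappa^+$, fix an increasing cofinal sequence $\langle\delta_i:i<\operatorname{cf}\delta\rangle$. Define $E_s\subseteq\kappa$ for $s\in{}^{<\kappa^+}2$ by
$$E_\emptyset=\kappa,\qquad E_{s^\frown0}=E_s\cap A_{|s|},\qquad E_{s^\frown1}=E_s\setminus A_{|s|},$$
and, when $|s|=\delta$ is a limit,
$$E_s=\begin{cases}\bigcap_{i<\operatorname{cf}\delta}E_{s\restriction\delta_i}&\text{if }\operatorname{cf}\delta<\kappa,\\[2pt] \{\gamma<\kappa:\gamma\in E_{s\restriction\delta_i}\text{ for all }i<\gamma\}&\text{if }\operatorname{cf}\delta=\kappa.\end{cases}$$
By induction, $s\subseteq s'$ implies $E_{s'}\subseteq^*E_s$. Consequently the sets at incomparable nodes have bounded intersection.

Call $s$ *long* if $\operatorname{cf}|s|=\kappa$. For long $s$, let $Y_s$ be the closed set of uniform ultrafilters on $\kappa$ that contain $E_u\setminus E_s$ for every $u\subsetneq s$. For $p\in Y_s$ and any node $u$,
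$$E_u\in p\iff u\subsetneq s.\tag{4}$$
Put $Y=\kappa\cup\bigcup\{Y_s:s\text{ long}\}$.

For long $s$ of length $\delta$, define a regressive map $\psi_s:\kappa\to\kappa$. If $\gamma\in E_s$, let $\psi_s(\gamma)=0$. Otherwise let $\psi_s(\gamma)$ be the least $i<\gamma$ with $\gamma\notin E_{s\restriction\delta_i}$. Then
$$\psi_s\text{ does not take the value }i\text{ on }E_{s\restriction\delta_i}\setminus E_s.\tag{5}$$

**Lemma 5.1.** *If $s\ne s'$ are long and $p\in Y_{s'}$, then $\psi_s(p)$ is principal.*

*Proof.* If $s\subsetneq s'$, then $E_s\in p$ and $\psi_s(p)=0$.

Otherwise, let $\delta=|s|$, and let $i$ be least such that $s{\restriction}\delta_i$ is not a proper initial segment of $s'$. By (4), $E_{s\restriction\delta_i}\notin p$. Since $s'$ is long, some $u\subsetneq s'$ extends $s{\restriction}\delta_j$ for all $j<i$. Then $E_u\subseteq^*\bigcap_{j<i}E_{s\restriction\delta_j}$, so this intersection belongs to $p$. Hence $\psi_s(p)=i$. ∎

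**Lemma 5.2.** *Let $G$ be a $\kappa$-complete filter on $Y$ for which every singleton of $\kappa$ is null. There is a long $s$ such that $\widehat{E_u}\setminus\widehat{E_s}$ is positive for every $u\subsetneq s$.*

*Proof.* If $B\subseteq\kappa$ is bounded, then $\widehat B\cap Y=B$ is null. Thus, modulo null sets, the $\widehat{E_s}$ decrease along branches and are disjoint at incomparable nodes. Let $T$ be the tree of nodes $s$ with $\widehat{E_s}$ positive, and let $T_\delta$ be its level $\delta$.

Say that $u$ *settles to* $s$ if $u\subsetneq s$ and $\widehat{E_u}\setminus\widehat{E_s}$ is null. Suppose the lemma fails. Then every long $s$ has an initial segment that settles to it. Note that if $u\in T$ settles to $s$, then $s\in T$, and every extension of $u$ in $T$ is comparable with $s$.

We prove by induction on $\delta<\kappa^+$ that
$$|T_\delta|<\kappa\quad\text{and}\quad Y\cap\bigcup_{s\in T_\delta}\widehat{E_s}\in G.\tag{6}$$
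The initial and successor steps are immediate.

*Limit $\delta$ with $\operatorname{cf}\delta<\kappa$.* By the definition of $E_s$ and (4), every $s$ of length $\delta$ satisfies
$$Y\cap\widehat{E_s}=Y\cap\bigcap_i\widehat{E_{s\restriction\delta_i}}.$$
By the inductive hypothesis, the sets $\bigcap_i\widehat{E_{u_i}}$, for $\langle u_i\rangle\in\prod_iT_{\delta_i}$, cover a member of $G$. There are fewer than $\kappa$ such sequences, because $\kappa$ is inaccessible. If the $u_i$ do not form a chain, the intersection is null. If they form a chain with union $s$, the intersection agrees with $\widehat{E_s}$ on $Y$. Every member of $T_\delta$ is such a union, so (6) follows.

*Limit $\delta$ with $\operatorname{cf}\delta=\kappa$.* Let $U$ consist of the nodes of $T$ of length $<\delta$ that settle to no node of length $\delta$. It is closed under initial segments. By our supposition, it has no branch of length $\delta$. Its levels at the heights $\delta_i$ have size $<\kappa$, so the tree property of $\kappa$ implies that one of them is empty.

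Hence there is $\alpha(\delta)<\delta$ such that every $u\in T_{\alpha(\delta)}$ settles to a node of length $\delta$. That node is the unique extension of $u$ in $T_\delta$. This proves (6).

By Fodor's lemma, $\alpha(\delta)$ has a constant value $\alpha$ on an unbounded set of $\delta<\kappa^+$ of cofinality $\kappa$. Fix $u\in T_\alpha$. Its unique extensions in $T$ to these levels form a chain. Their union $w\in{}^{\kappa^+}2$ has all its proper initial segments in $T$.

The sets $E_{w\restriction\beta}$ are therefore unbounded and $\subseteq^*$-decreasing. It follows that
$$\{E\subseteq\kappa:E_{w\restriction\beta}\subseteq^*E\text{ for some }\beta<\kappa^+\}$$
is a $\kappa$-complete filter containing the co-bounded sets. It contains each $A_\beta$ or its complement, a contradiction. ∎

### 5.2. The spaces

For a sequence $\vec s=\langle s_n:n<\omega\rangle$ of long nodes, let $\varphi_n^{\vec s}$ and $N_{\vec s}$ be given by (1) from the maps $\psi_{s_n}$. Define the closed set
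$$Z_{\vec s}=\{p\in\beta\kappa:\varphi_n^{\vec s}(p)\in Y_{s_n}\text{ for every }n\}.$$

Suppose $\vec s$ and $\vec u$ first differ at $m$, and let $p\in Z_{\vec u}$. For $n\le m$ we have $\varphi_n^{\vec s}(p)\in Y_{u_n}$. For $n>m$, the ultrafilter $\varphi_n^{\vec s}(p)$ is principal by Lemma 5.1. Writing $W=\kappa\cup\bigcup_{\vec s}Z_{\vec s}$ and using (2), we obtain:

- the sets $Z_{\vec s}$ are pairwise disjoint;
- every $\varphi_n^{\vec s}$ maps $W$ into $Y$;
- for $x\in W$, we have $N_{\vec s}(x)\in\omega^*$ if and only if $x\in Z_{\vec s}$.

For $k<2$, put
$$X_k=\kappa\cup\bigcup_{\vec s}\{p\in Z_{\vec s}:\chi(N_{\vec s}(p))=k\}.$$
Then $X_0\cap X_1=\kappa$. Let $F$ be a $\kappa$-complete filter on $X_k$, and suppose $\operatorname{adh}F$ misses $X_k$.

We choose long nodes $s_n$ and $\kappa$-complete filters $F=F_0\subseteq F_1\subseteq\cdots$ on $X_k$ such that
$$\{x\in X_k:\varphi_n(x)=\gamma\}\text{ is $F_n$-null for every }\gamma<\kappa.\tag{7}$$
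Here $\varphi_n$ depends only on $s_0,\dots,s_{n-1}$. Condition (7) holds for $n=0$ because $\operatorname{adh}F$ misses $\kappa$.

Given $F_n$, apply Lemma 5.2 to its image under $\varphi_n$ to obtain $s_n$. The sets
$$\{x\in X_k:E_u\setminus E_{s_n}\in\varphi_n(x)\}\qquad(u\subsetneq s_n)$$
are $F_n$-positive. Modulo $F_n$ they form a decreasing sequence whose length has cofinality $\kappa$. Together with $F_n$, they therefore generate a $\kappa$-complete filter $F_{n+1}$. By (5), condition (7) holds for $n+1$.

Write $N=N_{\vec s}$, $Z=Z_{\vec s}$ and $H_n=\operatorname{adh}F_n$. Since $\varphi_n[X_k]\subseteq Y$, condition (7) shows that $\{x\in X_k:B\in\varphi_n(x)\}$ is $F_n$-null for every bounded $B$. So $\varphi_n(p)$ is uniform for every $p\in H_n$. It follows that $\varphi_n[H_{n+1}]\subseteq Y_{s_n}$, and hence
$$\bigcap_nH_n\subseteq Z\cap H_0 .$$
By our supposition, $N[Z\cap H_0]$ contains no point of colour $k$.

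The set $Z$ is $F$-null. Otherwise, apply Lemma 2.1 to $N$ and the filter generated by $F$ and $Z\cap X_k$; this is allowed because $\mathfrak c<\kappa$. We obtain $x\in Z\cap X_k$ with $N(x)\in N[Z\cap H_0]$, although $N(x)$ has colour $k$.

Consequently $N(x)\in\omega$ for $F$-almost all $x$. By (7) with $\gamma=0$, we have $N(x)>n$ for $F_n$-almost all $x$. So there is an integer $m_n>n$ for which the clopen set $\{x\in\beta\kappa:N(x)=m_n\}$ is $F_n$-positive. Thus $m_n\in N[H_n]$.

Choose $q\in\omega^*$ of colour $k$ containing $\{m_n:n<\omega\}$. Each closed set $N[H_n]$ contains $m_j$ for all $j\ge n$, so it contains $q$. By compactness,
$$q\in N\Bigl[\bigcap_nH_n\Bigr]\subseteq N[Z\cap H_0].$$
This contradiction shows that $X_k$ is $\kappa$-compact, and proves the first assertion of Theorem C. If $2^\kappa=\kappa^+$, weak measurability applied to $\mathcal P(\kappa)$ gives measurability. ∎

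## 6. Proof of Theorem D

### 6.1. The combinatorial input

Lambie-Hanson and Lücke [LL, Theorem 3.4] proved that, for regular uncountable $\theta$, the principle $\square(\theta)$ implies $\square^{\mathrm{ind}}(\theta,\omega)$. The latter provides, for limit $\beta<\theta$, an integer $i(\beta)$ and clubs $C_{\beta,n}\subseteq\beta$ for $i(\beta)\le n<\omega$, with the following properties. Here $\operatorname{acc}C$ is the set of limit points of $C$ below $\sup C$.

- The sets $C_{\beta,n}$ increase with $n$.
- If $\alpha\in\operatorname{acc}C_{\beta,n}$, then $n\ge i(\alpha)$ and $C_{\alpha,n}=C_{\beta,n}\cap\alpha$.
- If $\alpha<\beta$ are limits, then $\alpha\in\operatorname{acc}C_{\beta,n}$ for some $n$.
- There are no club $C\subseteq\theta$ and integer $n$ with $C\cap\alpha=C_{\alpha,n}$ for all $\alpha\in\operatorname{acc}C$.

Put $a_n(\beta)=\operatorname{acc}C_{\beta,n}\cup\{\beta\}$ for $n\ge i(\beta)$, and $a_n(\beta)=\{\beta\}$ otherwise. Identify the nonzero limit ordinals below $\theta$ with $\theta$ by their increasing enumeration. We obtain sets $a_n(\beta)$, for all $\beta<\theta$ and $n<\omega$, satisfying:

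**(S1)** The sets $a_n(\beta)$ are closed, contain $\beta$, increase with $n$, and have union $\beta+1$.

**(S2)** If $\alpha\in a_n(\beta)$, then $a_n(\alpha)=a_n(\beta)\cap(\alpha+1)$.

**(S3)** For every unbounded $I\subseteq\theta$ and every $n$, there are $\alpha<\beta$ in $I$ with $\alpha\notin a_n(\beta)$.

If (S3) failed, the union of the clubs $C_{\beta,n}$ corresponding to $I$ would violate the last property above.

### 6.2. The spaces

For $a,a'\subseteq\theta$, let $\operatorname{sg}(a,a')=0$ if $a=a'$. Otherwise let it be $+1$ or $-1$ according as $\min(a\triangle a')$ lies in $a$ or in $a'$. For $\beta<\theta$, define $x_\beta\in\{-1,0,1\}^{\theta\times\omega}$ by
$$x_\beta(\gamma,n)=\operatorname{sg}\bigl(a_n(\beta)\cap(\gamma+1),\,a_n(\gamma)\bigr).$$
By (S1) and (S2), $x_\beta(\gamma,n)=0$ if and only if $\gamma\in a_n(\beta)$.

Let $K$ be the closure of $\{x_\beta:\beta<\theta\}$. It is compact and has weight $\le\theta$. Every $x\in K$ satisfies:

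**(P1)** If $x(\gamma,n)=0$, then $x(\gamma,n+1)=0$.

**(P2)** If $\gamma\in a_n(\gamma')$ and $x(\gamma,n)\ne0$, then $x(\gamma',n)=x(\gamma,n)$.

**(P3)** Suppose $\gamma<\gamma'$ and $\gamma\notin a_n(\gamma')$, and put $\varepsilon=\operatorname{sg}(a_n(\gamma),a_n(\gamma'))\ne0$. If $x(\gamma,n)=0$, then $x(\gamma',n)=\varepsilon$. If $x(\gamma',n)=0$, then $x(\gamma,n)=-\varepsilon$.

Each instance involves two coordinates, so it suffices to check it for $x=x_\beta$. There (P1) follows from (S1), and (P2) from (S2). Property (P3) holds because $a_n(\gamma)$ and $a_n(\gamma')$ first differ at an ordinal $\le\gamma$.

Put
$$Z_\gamma=\{x\in K:x(\gamma,n)\ne0\text{ for all }n\}.$$
These sets cover $K$. Otherwise some $x\in K$ and some $n$ would satisfy $x(\gamma,n)=0$ for unboundedly many $\gamma$, contrary to (S3) and (P3).

If $x\in Z_\gamma$ and $\gamma<\gamma'$, then $x(\gamma',n)=x(\gamma,n)$ for all large $n$ by (P2). By (P1), $x\in Z_{\gamma'}$.

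Fix a nonprincipal ultrafilter $\mathcal U$ on $\omega$. For $x\in Z_\gamma$, define
$$c(x)=\lim_{n\to\mathcal U}x(\gamma,n)\in\{-1,1\}.$$
By the preceding paragraph, this does not depend on $\gamma$. Let $X_\varepsilon=\{x\in K:c(x)=\varepsilon\}$ for $\varepsilon=\pm1$.

**Lemma 6.1.** *If $H\subseteq K$ is closed and is contained in no $Z_\gamma$, then $H$ meets both $X_1$ and $X_{-1}$.*

*Proof.* For each $\gamma$, pick $y_\gamma\in H\setminus Z_\gamma$, and put $R_\gamma=\{x(\gamma,\cdot):x\in H\}$. This is a closed subset of $\{-1,0,1\}^\omega$, and there are only $\mathfrak c$ such sets. Since $\theta>\mathfrak c$ is regular, there are an unbounded $I\subseteq\theta$, a set $R$ and an integer $m$ such that $R_\gamma=R$ and $y_\gamma(\gamma,m)=0$ for all $\gamma\in I$.

Given $\ell\ge m$, use (S3) to choose $\gamma<\gamma'$ in $I$ with $\gamma\notin a_\ell(\gamma')$. The sequences $y_\gamma(\gamma',\cdot)$ and $y_{\gamma'}(\gamma,\cdot)$ both lie in $R$. By (P1) and (P3), they have opposite nonzero values at every $n\in[m,\ell]$.

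By compactness, $R$ contains two sequences with opposite nonzero values at every $n\ge m$. Fix $\gamma\in I$ and write them as $x(\gamma,\cdot)$ and $x'(\gamma,\cdot)$, with $x,x'\in H$. By (P1), $x,x'\in Z_\gamma$, and $c(x)=-c(x')$. ∎

**Each $X_\varepsilon$ is Lindelöf.** Let $F$ be a countably complete filter on $X_\varepsilon$, and put $H=\operatorname{adh}F$. By Lemma 6.1, we may assume $H\subseteq Z_\gamma$ for some $\gamma$. Apply Lemma 2.1 to the map $x\mapsto x(\gamma,\cdot)$. We get $x\in X_\varepsilon$ and $y\in H$ with $x(\gamma,\cdot)=y(\gamma,\cdot)$. Then $x\in Z_\gamma$ and $c(y)=c(x)=\varepsilon$. So $y$ is a cluster point of $F$ in $X_\varepsilon$.

**The product $X_1\times X_{-1}$ is not $\theta$-compact.** For $\gamma<\theta$, let
$$W_\gamma=\{(x,y)\in X_1\times X_{-1}:x\text{ and }y\text{ agree on }(\gamma+1)\times\omega\}.$$
These closed sets decrease. Their intersection is empty because $X_1\cap X_{-1}=\emptyset$. As $\theta$ is regular, it suffices to show that each $W_\gamma$ is nonempty.

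For $\beta>\gamma$, the restriction of $x_\beta$ to $(\gamma+1)\times\omega$ is determined by the sequence $\langle a_n(\beta)\cap(\gamma+1):n<\omega\rangle$. By (S1) and (S2), each term is empty or equals $a_n(\alpha)$, where $\alpha\le\gamma$ is its maximum. All but finitely many terms equal $a_n(\gamma)$. So there are fewer than $\theta$ possible restrictions.

Choose an unbounded set $J$ of ordinals $\beta$ giving the same restriction, and let $H$ be the closure of $\{x_\beta:\beta\in J\}$. All points of $H$ agree on $(\gamma+1)\times\omega$. Since $x_\beta\notin Z_{\gamma'}$ whenever $\beta\ge\gamma'$, the set $H$ lies in no $Z_{\gamma'}$. By Lemma 6.1, $W_\gamma\ne\emptyset$.

The space $X=X_1\oplus X_{-1}$ now proves Theorem D. ∎

## 7. Remaining questions

1. Is every uncountable square compact cardinal strongly compact? Is it measurable without the hypothesis $2^\kappa=\kappa^+$?
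2. Is it consistent that $L(X\times Y)\le2^{\mathfrak c}$ for all Lindelöf $X,Y$? By Theorem A, no smaller bound is possible. By Theorem D, this bound requires $\square(\theta)$ to fail at every regular $\theta>2^{\mathfrak c}$.

## References

[BD] D. Buhagiar and M. Džamonja, *Square compactness and the filter extension property*, Fund. Math. 252 (2021). arXiv:1909.05474.

[Fr] H. Friedman, *Subtle cardinals and linear orderings*, Ann. Pure Appl. Logic 107 (2001), 1–34.

[Go] I. Gorelic, *On powers of Lindelöf spaces*, Comment. Math. Univ. Carolin. 35 (1994), 383–401.

[HJ] A. Hajnal and I. Juhász, *On square-compact cardinals*, Period. Math. Hungar. 3 (1973), 285–288.

[JSSS] R. Jensen, E. Schimmerling, R. Schindler and J. Steel, *Stacking mice*, J. Symbolic Logic 74 (2009), 315–335.

[LL] C. Lambie-Hanson and P. Lücke, *Squares, ascent paths, and chain conditions*, J. Symbolic Logic 83 (2018). arXiv:1709.04537.

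[Ma] P. E. Marun, *Square compactness and Lindelöf trees*, arXiv:2301.08233.

[Sc] J. Schanker, *Weakly measurable cardinals*, Math. Log. Quart. 57 (2011), 266–280.

[Sh] S. Shelah, *On some problems in general topology*, Contemp. Math. 192 (1996), 91–101.

[Ta] F. D. Tall, *Set-theoretic problems concerning Lindelöf spaces*, arXiv:1104.2796.

[U1] T. Usuba, *$G_\delta$-topology and compact cardinals*, Fund. Math. 246 (2019). arXiv:1709.07991.

[U2] T. Usuba, *Products of Lindelöf spaces with points $G_\delta$*, arXiv:1803.06181.
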